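# The optimal Lefschetz theorem for degeneracy loci

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the exact range of degrees in which the Lefschetz theorem holds for general, skew-symmetric and symmetric degeneracy loci of a section of an ample vector bundle. Debarre's range grows linearly with the number of rank strata that are forced to be non-empty. Ours grows quadratically, and it is optimal for every value of the numerical data. We also prove the Lefschetz theorem for the structure sheaf proposed by Manivel and Debarre, and the odd-rank case of the Fulton–Lazarsfeld connectedness conjecture.

## 1. Introduction

We work over $\mathbb C$. Let $X$ be a projective scheme of pure dimension $n$. Let $E,F$ be vector bundles on $X$ of ranks $e\le f$, and let $L$ be a line bundle. We consider three types of bundle $V$.

| type | $V$ | $\operatorname{rk}$ | $h$ | $c(j)$ | $\ell(s)$ |
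|---|---|---|---|---|---|
| (G) | $\mathrm{Hom}(E,F)$ | rank | $e$ | $(e-j)(f-j)$ | $s(s+2)$ |
| (A) | $\Lambda^2E^*\otimes L$ | half the rank | $\lfloor e/2\rfloor$ | $\binom{e-2j}{2}$ | $s(2s+3)$ |
| (S) | $\mathrm{Sym}^2E^*\otimes L$ | rank | $e$ | $\binom{e-j+1}{2}$ | $s(s+3)/2$ |

**Throughout, $V$ is ample** of rank $N$, $u$ is an arbitrary section of $V$, and $0\le r<h$. Put
$$C_j=\{v\in V:\operatorname{rk}v\le j\},\qquad D_j=u^{-1}(C_j),\qquad \delta(j)=n-c(j),$$
with $C_{-1}=\varnothing$. The scheme structures are given by minors or Pfaffians, and $\delta(j)$ is the expected dimension of $D_j$. When $\delta(r)\ge0$, put
$$t=\max\{s:\ 0\le s\le r,\ \delta(r-s)\ge0\}.$$

### Previous results

Fulton and Lazarsfeld [FL1] proved in type (G) that $D_r$ is connected if $X$ is irreducible and $\delta(r)\ge1$. The Segre variety shows that the restriction $H^i(X,\mathbb Z)\to H^i(D_r,\mathbb Z)$ need not be bijective for all $i<\delta(r)$.

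To my knowledge, the best general bijectivity results are those of Debarre [De, Théorèmes 2.2 and 5.1]. For $X$ an irreducible local complete intersection, he proves bijectivity for $i\le m$ in the following cases.

- Type (G), if $\lfloor m/2\rfloor\le r$ and $\delta(r-\lfloor m/2\rfloor)\ge\varepsilon(m)$. Here $\varepsilon(m)=m+1$ for $m<2$, and $\varepsilon(m)=m\bmod 2$ otherwise.
- Type (A), if $\lfloor m/4\rfloor\le r$ and $\delta(r-\lfloor m/4\rfloor)\ge\varepsilon'(m)$. Here $\varepsilon'(m)=m+1$ for $m<4$, and $\varepsilon'(m)=m\bmod 4$ otherwise.

These hypotheses force $m\le 2t+1$ and $m\le4t+3$ respectively.

There is a second bound in the special case where $u$ is a matrix of sections of one ample line bundle. Bruns–Schwänzl [BS] and Barile [Ba] show that $D_r$ is then cut out set-theoretically by $N-\ell(r)$ equations. This gives bijectivity for $i<\delta(0)+\ell(r)$.

### New results

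Define
$$\boxed{\ \nu=\min_{0\le s\le r}\Big(\ell(s)+\max\{\delta(r-s),-1\}\Big).\ }$$

**Theorem A.** *If $X$ is a local complete intersection, then $H_i(X,D_r;\mathbb Z)=0$ for $i\le\nu$. Hence $H^i(X,\mathbb Z)\to H^i(D_r,\mathbb Z)$ is bijective for $i<\nu$ and injective for $i=\nu$.*

Nothing is assumed about the dimension or the singularities of $D_r$.

**Theorem B.** *For each type and all values of $n,e,f,r$ with $\delta(r)\ge0$, there is an example with $X=\mathbb P^n$ and $H_{\nu+1}(X,D_r;\mathbb Z)\ne0$. In types (G) and (A), the map $H^\nu(X,\mathbb Q)\to H^\nu(D_r,\mathbb Q)$ is not surjective in this example.*

To evaluate $\nu$, put
$$g(s)=\ell(s)+\delta(r-s).$$
The difference $\ell(s+1)-\ell(s)$ equals $2s+3$, $4s+5$, $s+2$ in the three types. Since $r<h$, it is at most $c(r-s-1)-c(r-s)$. So **$g$ is non-increasing**. For $\delta(r)\ge 0$ we get
$$\nu=\begin{cases}\min\{g(t),\ \ell(t+1)-1\}&\text{if }t<r,\\ g(r)&\text{if }t=r.\end{cases}\tag{1}$$
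In particular $\ell(t)\le\nu\le\delta(r)$, so the range is quadratic in $t$.

Theorem A contains both of Debarre's theorems. Let $m$ satisfy his hypothesis, and let $s=\lfloor m/2\rfloor$ or $\lfloor m/4\rfloor$ according to the type. Then $g(s)>m$ and $\ell(s+1)-1>m$, so $\nu>m$.

For example, take type (G) with $e=f=20$, $r=10$ and $n=225$. Debarre's theorem gives bijectivity for $i\le10$, and the bound $\delta(0)+\ell(r)$ is negative. Theorem A gives bijectivity for $i\le34$, and Theorem B shows that it can fail for $i=35$.

For the structure sheaf we obtain the full range.

**Theorem C.** *Suppose that $X$ is smooth and $D_r$ has the expected dimension $\delta(r)$. Then $H^i(X,\mathcal O_X)\to H^i(D_r,\mathcal O_{D_r})$ is bijective for $i<\delta(r)$ and injective for $i=\delta(r)$. If moreover $\nu\ge3$, then $\operatorname{Pic}X\to\operatorname{Pic}D_r$ is bijective.*

The first assertion was asked for by Manivel [Ma, §3]. Debarre restates it as a conjecture in types (G) and (A) [De, §§3, 5]. Manivel proved it under stronger positivity hypotheses. Laytimi [La] obtained special cases, including $r=e-1$ and $e=f=r+2$ in type (G). Chaput [Ch] treated type (S) for $e-r\le4$, with the loss of one degree. Debarre's isomorphisms of Picard groups require $D_r$ to be normal, whereas here it may be reducible or non-reduced.

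**Theorem D.** *Let $V$ be any ample bundle of rank $N$ on a projective scheme. Let $C\subset V$ be an irreducible closed $\mathbb C^*$-stable subvariety with $\dim C>N$. Then $u^{-1}(C)$ is non-empty and connected for every section $u$. In particular, in all three types, $D_r$ is connected if $X$ is irreducible and $\delta(r)\ge1$.*

Connectedness in types (A) and (S) was conjectured in [FL2, p. 50]. Tu [Tu] proved it in type (A), and in type (S) for even $r$. For odd $r$ it was known when $\delta(r)\ge e-r$ [HT], and in small corank under further hypotheses [La, Ch].

**Method.** We use the affine variety that underlies Sommese's theorem and [FL1] (see [Laz, §7.1]), but we apply Artin's vanishing theorem on it to the Fourier transform of a perverse sheaf. The link between such transforms and Lefschetz theory goes back to Brylinski [Br]. Theorem C combines the Kempf–Lascoux–Weyman construction [We] with Le Potier's method.

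## 2. A Lefschetz theorem for monodromic complexes

In this section $V$ is any ample bundle of rank $N$ on a projective scheme $X$, with zero section $z$. Complexes are bounded and constructible, with coefficients in a field $k$.

We write $D^{\ge a}$ for the standard $t$-structure and ${}^pD^{\ge a}$ for the middle perverse one. A complex on $V$ is *monodromic* if its cohomology sheaves are locally constant on the $\mathbb C^*$-orbits. We use the following standard facts.

- **(P1)** Direct image $R\iota_*$ under a locally closed embedding preserves ${}^pD^{\ge b}$. Restriction to the zero set of one function sends ${}^pD^{\ge b}$ to ${}^pD^{\ge b-1}$ [BBD, §§1.4, 4.1].
- **(P2)** A local system on a local complete intersection of pure dimension $m$ lies in ${}^pD^{\ge m}$ [Di, Theorem 5.1.20].
- **(P3)** If $W$ is affine and $K\in{}^pD^{\ge b}(W)$, then $H^i_c(W,K)=0$ for $i<b$ [KS, Theorem 10.3.8].
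- **(P4)** If $K$ is monodromic, then $R\Gamma(V,K)\to R\Gamma(X,z^*K)$ is an isomorphism. Dually, $z^!K$ is the direct image of $K$ on $X$ with proper supports [KS, Proposition 3.7.5].
- **(P5)** Let $K$ be monodromic. Its Fourier–Sato transform $\widehat K$ is obtained by pulling $K$ back to $\{(\xi,v)\in V^*\times_XV:\operatorname{Re}\xi(v)\le0\}$ and taking the direct image on $V^*$ with proper supports. If $K\in{}^pD^{\ge b}$, then $\widehat K\in{}^pD^{\ge b+N}$ [KS, Proposition 10.3.18].

Statement (P5) is local on $X$, so it holds for singular $X$ by embedding locally in a manifold.

Let $\Phi^i(K)$ be the cohomology of the pair $(V,u(X))$ with coefficients in $K$. This is a cohomological functor of $K$, and there is an exact sequence
$$\cdots\to\Phi^i(K)\to H^i(V,K)\to H^i(X,u^*K)\to\Phi^{i+1}(K)\to\cdots\tag{2}$$

**Proposition 1.**

(a) *If $K\in D^{\ge a}$, then $\Phi^i(K)=0$ for $i<a$.*

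(b) *If $K$ is monodromic and $K\in{}^pD^{\ge b}$, then $\Phi^i(K)=0$ for $i\le b-N$.*

*Proof.* Part (a) follows from (2). For (b), let
$$W=\{\xi\in V_x^*:\ x\in X,\ \xi(u(x))=-1\}.$$
Let $\mathbb P(V^*)$ be the bundle of lines in $V^*$. Then $W$ is isomorphic to the open subset of $\mathbb P(V^*)$ where $u$, viewed as a section of the ample line bundle $\mathcal O(1)$, does not vanish. So $W$ is affine. By (P5), (P1) and (P3),
$$H^i_c(W,\widehat K)=0\quad\text{for } i<b+N-1.$$
It therefore suffices to prove
$$H_c^{i+2N-2}(W,\widehat K)\cong\Phi^i(K).\tag{3}$$
We repeatedly use that a closed half-space $\mathbb R^a\times[0,\infty)$ has no compactly supported cohomology.

*Step 1: reduction to a half-plane.* By base change, $R\Gamma_c(W,\widehat K)=R\Gamma_c(B,\beta^*K)$, where
$$B=\{(\xi,v)\in W\times_XV:\operatorname{Re}\xi(v)\le0\},\qquad\beta(\xi,v)=v.$$
Let $B_0\subset B$ be the closed subset where $v$ is a multiple of $u(x)$. If $v$ and $u(x)$ are linearly independent, then $\beta^{-1}(v)$ is a closed half-space. The projection formula gives $R\Gamma_c(B\smallsetminus B_0,\beta^*K)=0$.

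Put $\Pi=\{\lambda\in\mathbb C:\operatorname{Re}\lambda\ge0\}$ and $X^\circ=\{u\neq0\}$. Define
$$\mu:X\times\Pi\to V,\qquad\mu(x,\lambda)=\lambda u(x).$$
Then $B_0\cong W\times\Pi$ is a bundle of complex affine spaces of dimension $N-1$ over $X^\circ\times\Pi$. Hence
$$H_c^{i+2N-2}(W,\widehat K)\cong H^i_c(X^\circ\times\Pi,\mu^*K)\cong H^i_c(X\times\Pi,\mu^*K).$$
The second isomorphism holds because $\mu^*K$ is constant on $\{x\}\times\Pi$ when $u(x)=0$.

*Step 2: reduction to a segment.* Let $J\subset\Pi\smallsetminus\{0\}$ be locally closed and homeomorphic to a closed half-space. Since $K$ is monodromic, the cohomology sheaves of $\mu^*K$ are constant on each $\{x\}\times J$. So $R\Gamma_c(X\times J,\mu^*K)=0$.

Apply this first to the two quadrants $\{\operatorname{Re}\lambda\ge0,\ \pm\operatorname{Im}\lambda>0\}$, and then to $[1,\infty)$. We obtain
$$H^i_c(X\times\Pi,\mu^*K)\cong H^i_c(X\times[0,1),\mu^*K)=H^i(X\times[0,1],X\times\{1\};\mu^*K).$$
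Taking $J=(0,1]$ shows that $R\Gamma(X\times[0,1],\mu^*K)$ restricts isomorphically to $R\Gamma(X,z^*K)$. By (P4), the pull-back $R\Gamma(V,K)\to R\Gamma(X\times[0,1],\mu^*K)$ is then an isomorphism. Its composite with restriction to $X\times\{1\}$ is $u^*$. So the last relative group is $\Phi^i(K)$, which proves (3). ∎

**Proof of Theorem D.** Let $K=IC_C[-\dim C]$, with rational coefficients. It is monodromic and lies in $D^{\ge0}\cap{}^pD^{\ge\dim C}$. The sheaf $\mathcal H^0K$ is the direct image of the constant sheaf on the smooth locus of $C$. Hence $H^0(V,K)=\mathbb Q$ and $\mathbb Q_C\subset\mathcal H^0K$.

By Proposition 1(b), $\Phi^0(K)=\Phi^1(K)=0$. So $H^0(X,u^*\mathcal H^0K)=\mathbb Q$. The sheaf $u^*\mathcal H^0K$ is supported on $u^{-1}(C)$ and contains the constant sheaf of that set. Thus $u^{-1}(C)$ is non-empty and connected.

For the last assertion, $C_r$ is irreducible of dimension $N+\delta(r)$. ∎

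## 3. Proof of Theorem A

Let $M$ be a vector space of matrices of one of the three types. Write $M_s$ for the locus $\operatorname{rk}\le s$ and $M_s^\circ$ for the locus $\operatorname{rk}=s$. The following computation is of the kind used in [BS, Ba] to bound arithmetic ranks.

**Lemma 2.** *Suppose $M_s\ne M$. Then $H^i_{\{0\}}(M_s,k)=0$ for $i<\ell(s)$. For $i=\ell(s)$ this space is one-dimensional, provided that $\operatorname{char}k=2$ in type (S).*

*Proof.* Let $j\ge1$. Taking the kernel, and also the image in type (G), makes $M_j^\circ$ a fibre bundle over a Grassmannian or a product of two. The fibre $U_j$ is, according to the type, the space of invertible $j\times j$ matrices, invertible skew-symmetric $2j\times2j$ matrices, or invertible symmetric $j\times j$ matrices. In each case $U_j$ is smooth of complex dimension
$$d_j=\ell(j-1)+1.$$

By polar decomposition, $U_j$ is homotopy equivalent to $\mathrm U(j)$, $\mathrm U(2j)/\mathrm{Sp}(j)$ or $\mathrm U(j)/\mathrm O(j)$. These are closed connected manifolds of real dimension $d_j$, and the first two are orientable. By Poincaré duality, $H^i_c(U_j,k)$ vanishes for $i<d_j$. It is one-dimensional for $i=d_j$, under the stated proviso. The base of the bundle is compact and simply connected, so the same holds for $H^i_c(M_j^\circ,k)$.

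Since $d_{j+1}\ge d_j+2$, the exact sequences of the rank stratification give
$$H^i_c(M\smallsetminus M_s,k)\cong H^i_c(M^\circ_{s+1},k)\quad\text{for }i\le d_{s+1}=\ell(s)+1.$$
In this range $H^i_c(M,k)=0$, because $d_{s+1}\le\dim M<2\dim M$. Therefore $H^i_c(M_s,k)\cong H_c^{i+1}(M_{s+1}^\circ,k)$ for $i\le\ell(s)$. Finally, $H^i_c(M_s,k)=H^i_{\{0\}}(M_s,k)$ by (P4). ∎

Now let $X$ be a local complete intersection, and let $K=k_{C_r}$, viewed on $V$. The projection $C_r\to X$ is a homotopy equivalence and $u^*K=k_{D_r}$. So
$$\Phi^i(K)\cong H^i(X,D_r;k).$$
For $0\le s\le r$, let $\iota_s$ be the inclusion of $\Sigma_s=C_{r-s}\smallsetminus C_{r-s-1}$ in $V$, and put
$$K_s=R\iota_{s*}\iota_s^!K.$$

Near a point of $\Sigma_s$, choose frames in which the upper left block of $\operatorname{rk}$ equal to $r-s$ is invertible, and use its Schur complement as a coordinate. This identifies $(V,C_r,\Sigma_s)$ locally with $\Sigma_s\times(M',M'_s,\{0\})$. Here $M'$ is a matrix space of the same type, with maximal $\operatorname{rk}$ equal to $h-r+s>s$.

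Hence $\mathcal H^i(\iota_s^!K)$ is a local system with stalk $H^i_{\{0\}}(M'_s,k)$. By Lemma 2 it vanishes for $i<\ell(s)$.

The stratum $\Sigma_s$ is smooth over $X$, so it is a local complete intersection of pure dimension $N+\delta(r-s)$. By (P2) and (P1),
$$K_s\in D^{\ge\ell(s)}\cap{}^pD^{\ge N+g(s)}.$$
All the complexes considered here are monodromic, because the strata are $\mathbb C^*$-stable. The two parts of Proposition 1 give
$$\Phi^i(K_s)=0\quad\text{for }i\le\max\{\ell(s)-1,\ g(s)\}.\tag{4}$$

The local cohomology triangles for the filtration $C_0\subset\dots\subset C_r$ exhibit $K$ as an iterated extension of $K_0,\dots,K_r$. The minimum over $s$ of the bounds in (4) is $\nu$. Thus $H^i(X,D_r;k)=0$ for $i\le\nu$ and every field $k$. The groups $H_i(X,D_r;\mathbb Z)$ are finitely generated, so Theorem A follows from the universal coefficient theorem. ∎

## 4. Proof of Theorem B

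Take $k=\mathbb Q$ in types (G) and (A), and $k=\mathbb F_2$ in type (S). Let $X=\mathbb P^n$, let $E$ be trivial, and let $F=\mathcal O(d)^f$ or $L=\mathcal O(d)$. Then $V=M\otimes\mathcal O(d)$. We construct $u$ such that $\Phi^{\nu+1}(K)\neq0$ for large $d$.

**The section.** A general section $u_1$ of $M\otimes\mathcal O(1)$ is transverse to the rank strata. So $D_{r-t-1}(u_1)$ is empty, and $Z=D_{r-t}(u_1)$ is smooth of pure dimension $m=\delta(r-t)$, with $0\le m<n$. It is non-empty by Theorem A.

Let $\phi:\mathbb P^n\to\mathbb P^n$ be the map $[x_i]\mapsto[x_i^d]$ followed by a general projective transformation, and put $u=\phi^*u_1$. Then $D_{r-t-1}=\varnothing$, and $D_{r-t}=\phi^{-1}(Z)$ is smooth by Kleiman's transversality theorem.

The sheaf $\phi_*\mathcal O$ is the sum of the line bundles $\mathcal O(-|a|/d)$ over all $a\in\{0,\dots,d-1\}^{n+1}$ whose sum $|a|$ is divisible by $d$. Exactly $\binom{d-1}{n}$ of these summands are $\mathcal O(-n)$.

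Also $H^m(Z,\mathcal O(-n))\ne0$. Indeed, by the trace of a finite linear projection $Z\to\mathbb P^m$, this group contains $H^m(\mathbb P^m,\mathcal O(-n))$, and $n>m$. Hodge theory now gives
$$\dim H^m(D_{r-t},k)\ \ge\ h^m(\mathcal O_{D_{r-t}})\ \ge\ \binom{d-1}{n}.\tag{5}$$

**The lowest local systems.** By Lemma 2, $\mathcal L_s=\mathcal H^{\ell(s)}(\iota_s^!K)$ is a local system of rank one on $\Sigma_s$. We claim that it is trivial.

This is automatic for $k=\mathbb F_2$. In types (G) and (A), $\mathcal L_s$ is equivariant under $GL_e\times GL_f$ or $GL_e$. This group acts transitively on each fibre of $\Sigma_s\to\mathbb P^n$, with connected stabilizers. So $\mathcal L_s$ is trivial on the fibres. It is then trivial because $\mathbb P^n$ is simply connected.

**Splitting $K$ at the stratum $t$.** Let $j$ be the inclusion of $V\smallsetminus C_{r-t-1}$ in $V$. Consider the triangle
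$$K'\to K\to K''\xrightarrow{+1},\qquad K''=Rj_*j^*K.$$
The complex $K''$ is an iterated extension of $K_0,\dots,K_t$. Since $g$ is non-increasing, (4) gives
$$\Phi^i(K'')=0\quad\text{for }i\le g(t).\tag{6}$$

If $t=r$, then $K'=0$. If $t<r$, then $K'$ is supported on $C_{r-t-1}$, which $u(X)$ does not meet, so $\Phi^i(K')=H^i(V,K')$. There is a morphism $K'\to K_{t+1}$ whose fibre is an iterated extension of the $K_s$ with $s\ge t+2$. That fibre lies in $D^{\ge\ell(t+1)+2}$. Therefore
$$\Phi^i(K')=0\ \text{ for }i<\ell(t+1),\qquad\Phi^{\ell(t+1)}(K')\cong H^0(\Sigma_{t+1},\mathcal L_{t+1})=k.\tag{7}$$

By (1) there are two cases.

*Case 1: $t<r$ and $\nu=\ell(t+1)-1\le g(t)$.* By (6), $\Phi^{\nu+1}(K')$ injects into $\Phi^{\nu+1}(K)$. It is non-zero by (7).

*Case 2: $\nu=g(t)=\ell(t)+m$, and either $t=r$ or $\ell(t+1)\ge\nu+2$.* Consider the morphisms
$$R\iota_{t*}\mathcal L_t[-\ell(t)]\longrightarrow K_t\longrightarrow K''.$$
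The cone of the first is $R\iota_{t*}\tau_{>\ell(t)}\iota_t^!K$, which lies in ${}^pD^{\ge N+\nu+1}$. The cone of the second is an iterated extension of $K_0,\dots,K_{t-1}$. By Proposition 1(b) and (4), $\Phi^\nu$ vanishes on both cones. Hence
$$\Phi^{m+1}(R\iota_{t*}k)\hookrightarrow\Phi^{\nu+1}(K'').$$

Since $u(X)$ misses $C_{r-t-1}$, we have $u^*R\iota_{t*}k=k_{D_{r-t}}$. By (2), the left side contains the cokernel of $H^m(\Sigma_t,k)\to H^m(D_{r-t},k)$. Moreover $\dim\Phi^{\nu+2}(K')\le1$ by (7). Using (5), we obtain
$$\dim\Phi^{\nu+1}(K)\ \ge\ \binom{d-1}{n}-\dim H^m(\Sigma_t,k)-1.$$
The fibre of $\Sigma_t\to\mathbb P^n$ does not depend on $d$. So $\dim H^m(\Sigma_t,k)$ is bounded independently of $d$, by the Leray spectral sequence. The right side is therefore positive for large $d$.

In both cases $H^{\nu+1}(X,D_r;k)\ne0$. Since $H_\nu(X,D_r;\mathbb Z)=0$, it follows that $H_{\nu+1}(X,D_r;\mathbb Z)\ne0$.

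Finally, $\dim D_r\ge\delta(r)\ge\nu$, so $H^{\nu+1}(\mathbb P^n,\mathbb Q)\to H^{\nu+1}(D_r,\mathbb Q)$ is injective. In types (G) and (A), the non-zero group $H^{\nu+1}(X,D_r;\mathbb Q)$ is thus the cokernel of restriction in degree $\nu$. ∎

## 5. Proof of Theorem C

In this section $X$ is smooth. Let $M$ be the typical fibre of $V$. The variety $M_r$ has rational singularities, and in particular is Cohen–Macaulay [We, Chapter 6].

The minimal free resolution of $\mathbb C[M_r]$ over $\mathbb C[M]$ can be chosen equivariant under the structure group. Its terms are $\mathbb C[M]\otimes T_i$, where
$$T_i=\operatorname{Tor}_i^{\mathbb C[M]}(\mathbb C[M_r],\mathbb C).$$
Let $\mathcal T_i$ be the associated vector bundles on $X$, so that $\mathcal T_0=\mathcal O_X$. Their pull-backs to $V$ form a resolution of $\mathcal O_{C_r}$ whose differentials vanish along the zero section. Thus
$$\mathbf Lz^*\mathcal O_{C_r}\cong\bigoplus_i\mathcal T_i[i].\tag{8}$$

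Theorem C follows from a vanishing theorem that does not involve $u$.

**Theorem 3.** *If $X$ is smooth and $V$ is ample, then $H^{q+i}(X,\mathcal T_i)=0$ for all $i\ge1$ and $q<\delta(r)$.*

**Deduction of Theorem C.** Since $M_r$ is Cohen–Macaulay and $D_r$ has the expected codimension, the resolution remains exact after pull-back by $u$. We get a finite resolution
$$\cdots\to\mathcal T_2\to\mathcal T_1\to\mathcal I_{D_r}\to0.$$
For $q\le\delta(r)$, Theorem 3 gives $H^{q+i-1}(X,\mathcal T_i)=0$ for all $i\ge1$. Hence $H^q(X,\mathcal I_{D_r})=0$, which is the first assertion.

If $\nu\ge3$, then also $\delta(r)\ge3$. Restriction is then bijective on $H^1$ and $H^2$ of both $\mathbb Z$ and $\mathcal O$. The exponential sequence is exact on any complex space, reduced or not. So GAGA and the five lemma give $\operatorname{Pic}X\cong\operatorname{Pic}D_r$. ∎

To prove Theorem 3 we need a known variant of Nakano vanishing, due to Esnault and Viehweg (see [EV]). We recall the argument.

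**Lemma 4.** *Let $Y$ be smooth and projective of pure dimension $y$. Let $\gamma:Y\to P$ be a morphism to a projective variety with $\dim(Y\times_PY)\le y+\rho$. If $A$ is the pull-back of an ample line bundle on $P$, then*
$$H^b(Y,\Omega^a_Y\otimes A^{-1})=0\quad\text{for }a+b<y-\rho.$$

*Proof.* We use induction on $y$. For large $m$, let $H\in|A^m|$ be the pull-back of a general very ample divisor $H_0\subset P$. Then $H$ is smooth, possibly empty, and $\dim(H\times_PH)\le y-1+\rho$.

Let $\widetilde Y\to Y$ be the associated cyclic cover of degree $m$. Let $\widetilde H$ be the reduced preimage of $H$, and put $U=\widetilde Y\smallsetminus\widetilde H$. The map $U\to P\smallsetminus H_0$ is proper with affine target. Its fibres have dimension at least $j$ only over a set of dimension at most $y+\rho-2j$.

By Artin vanishing and the Leray spectral sequence, $H^i(U,\mathbb C)=0$ for $i>y+\rho$. Dually, $H^i_c(U,\mathbb C)=0$ for $i<y-\rho$. Deligne's degeneration theorem gives, for $a+b<y-\rho$,
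$$0=H^b\big(\widetilde Y,\Omega^a_{\widetilde Y}(\log\widetilde H)(-\widetilde H)\big)=\bigoplus_{j=1}^mH^b\big(Y,\Omega^a_Y(\log H)\otimes A^{-j}\big).$$
Now twist the sequence $0\to\Omega^a_Y\to\Omega^a_Y(\log H)\to\Omega_H^{a-1}\to0$ by $A^{-1}$, and apply the induction hypothesis to $H$. ∎

### Proof of Theorem 3 in types (G) and (A), and in type (S) for even $r$

Let $\pi:G\to X$ be the Grassmann bundle of subspaces $S\subset E$ of codimension $b$, and let $Q$ be the quotient of $\pi^*V$ given by restriction to $S$. The table specifies $b$ and $Q$, and defines numbers $\kappa(j)$ and $\rho$.

| type | $b$ | $Q$ | $\kappa(j)$ | $\rho$ |
|---|---|---|---|---|
| (G) | $r$ | $\mathrm{Hom}(S,F)$ | $j(f-e+r+j)$ | $0$ |
| (A) | $r$ | $\Lambda^2S^*\otimes L$ | $\binom j2$ | $\binom{b+1}2$ |
| (S) | $r/2$ | $\mathrm{Sym}^2S^*\otimes L$ | $\binom{j+1}2$ | $\binom b2$ |

Put $n'=\dim G=n+b(e-b)$ and $N'=\operatorname{rank}Q$. A direct computation in each row gives
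$$n'-N'-\rho=\delta(r),\qquad bj-\kappa(j)\le\rho\ \text{ for all integers }j\ge0.\tag{9}$$

*Step 1: the dimension estimate.* Let $Y=\mathbb P(Q^*)$ be the bundle of lines in $Q^*$. It has dimension $y=n'+N'-1$. The inclusion $Q^*\subset\pi^*V^*$ gives a morphism $\gamma:Y\to P=\mathbb P(V^*)$, and $\mathcal O_Y(1)$ is the pull-back of the ample bundle $\mathcal O_P(1)$.

A point of $Y$ is a pair $(S,[\xi])$, where $\xi$ is a map $F\to E$ or $E^*\otimes L\to E$ with image in $S$. The locus where $\operatorname{im}\xi$ has codimension $j$ in $S$ is empty or has codimension $\kappa(j)$ in $Y$. The fibre of $\gamma$ through such a point is the Grassmannian of $j$-planes in $E/\operatorname{im}\xi$, which has dimension $bj$. By (9),
$$\dim(Y\times_PY)\le y+\rho.$$

*Step 2: Le Potier's argument.* We claim that
$$H^{q+d}(G,\Lambda^dQ^*)=0\quad\text{for }d\ge1\text{ and }q<\delta(r).\tag{10}$$
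We may assume $d\le N'$. The bundle $\Omega_Y^{n'+d-1}(d)$ has a filtration with graded pieces
$$\Omega_G^{n'-i}\otimes\Omega_{Y/G}^{d-1+i}(d),\qquad i\ge0.$$
By Bott's formula, the derived direct image of this piece on $G$ is zero for $i>0$, and is $\omega_G\otimes\Lambda^dQ$ for $i=0$. So $\Omega_Y^{n'+d-1}(d)$ and $\omega_G\otimes\Lambda^dQ$ have the same cohomology. Serre duality on $G$ and on $Y$ gives
$$H^{q+d}(G,\Lambda^dQ^*)\cong H^{q+d+N'-1}\big(Y,\Omega_Y^{N'-d}(-d)\big).$$
By Lemma 4 this group vanishes when $q+2N'-1<y-\rho$. By (9), that condition is $q<\delta(r)$.

*Step 3: comparison with the resolution.* Let $Z\subset G\times_XV$ be the total space of $\ker(\pi^*V\to Q)$, and let $\psi:Z\to V$ be the projection. It is proper, and its image is $C_r$. In types (A) and (S), this is because a form has an isotropic subspace of codimension $b$ exactly when its ordinary rank is at most $2b$.

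We use the following result [Bh, Theorem 2.12]. If a complex variety $C$ has rational singularities and $\psi:Z\to C$ is proper and surjective, then $\mathcal O_C$ is a direct summand of $R\psi_*\mathcal O_Z$. This applies to $C_r$.

The Koszul resolution of $\mathcal O_Z$ on $G\times_XV$ has terms $\Lambda^dQ^*$, and its differentials vanish along the zero section. Since $G\times_XV\to V$ is flat, base change gives
$$\mathbf Lz^*R\psi_*\mathcal O_Z\cong\bigoplus_{d\ge0}R\pi_*\Lambda^dQ^*[d].$$
Together with (8), this yields for every $q$ an injection
$$\bigoplus_{i\ge0}H^{q+i}(X,\mathcal T_i)\hookrightarrow\bigoplus_{d\ge0}H^{q+d}(G,\Lambda^dQ^*).$$
For $q<\delta(r)$, the right side is $H^q(G,\mathcal O_G)=H^q(X,\mathcal O_X)$, by (10). The term $i=0$ on the left already has this dimension. So all the other terms vanish. ∎

### Proof of Theorem 3 in type (S) for odd $r$

We reduce to even rank by adding a line bundle to $E$. A similar device appears in [Ch].

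It suffices to prove the vanishing after pull-back by a finite surjective morphism from a smooth projective variety. Such a pull-back preserves ampleness, and it is injective on cohomology by the trace. By Bloch and Gieseker [Laz, Theorem 4.1.10], any line bundle acquires a root of any given order on such a cover.

We may thus assume that $L$ is a square and absorb its root into $E$. This changes neither $V$ nor the $\mathcal T_i$. Now $V=\mathrm{Sym}^2E^*$, and $E^*$ is ample.

For $i\ge1$, the representation $T_i$ is a sum of Schur modules $\mathbb S_\lambda\mathbb C^e$ with $|\lambda|>0$, and $\mathcal T_i$ is the corresponding sum of bundles $\mathbb S_\lambda E$. Fix one such $\lambda$. We must show that $H^{q+i}(X,\mathbb S_\lambda E)=0$ for $q<\delta(r)$.

Let $M'$ be the space of symmetric matrices of size $e+1$, and let $T'_i$ be the Tor modules of $M'_{r+1}$. The integer $r+1$ is even, and $M'_{r+1}\subset M'$ has the same codimension as $M_r\subset M$.

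The $GL_e$-equivariant map $M\to M'$, $v\mapsto v\oplus(1)$, pulls $M'_{r+1}$ back to $M_r$ as a scheme. Since $M'_{r+1}$ is Cohen–Macaulay and the codimensions agree, its minimal resolution pulls back to an equivariant free resolution of $\mathbb C[M_r]$. Hence $T_i$ is a $GL_e$-subquotient of $T'_i$.

As $T'_i$ is a polynomial representation of $GL_{e+1}$, its restriction to $GL_e\times GL_1$ therefore has a summand $\mathbb S_\lambda\mathbb C^e\otimes\chi^w$ with $w\ge0$. Here $\chi$ is the standard character of $GL_1$.

Ampleness of $E^*$ persists under small rational twists [Laz, §6.2]. After taking a high root of an ample line bundle on a further cover, we get an ample line bundle $B$ such that $E^*\otimes B^{-w}$ is ample. Put
$$E'=(E\otimes B^w)\oplus B^{-|\lambda|}.$$
Then $E'^*$ is ample, and so is $\mathrm{Sym}^2E'^*$. Let $\mathcal T_i'$ be the bundle associated with $T'_i$ and $E'$. The even case gives $H^{q+i}(X,\mathcal T'_i)=0$ for $q<\delta(r)$. But $\mathcal T'_i$ has the direct summand
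$$\mathbb S_\lambda(E\otimes B^w)\otimes B^{-w|\lambda|}\cong\mathbb S_\lambda E.$$
This completes the proof of Theorem 3, and hence of Theorem C. ∎
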